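\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\En}{\mathcal E}
\newcommand{\M}{\operatorname{M}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Maximal multilinear averages via a monotone energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Demeter, Tao and Thiele on maximal multilinear averages, which contains Lacey's bilinear maximal theorem. The time-frequency analysis is replaced by one energy that decreases under a heat flow. In an appendix we combine the method with the Balog--Szemer\'edi--Gowers theorem to bound the bilinear maximal function slightly below the exponent $2/3$.
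\end{abstract}
\maketitle

\section{Introduction}

Let $n\ge3$ and $m\ge1$, and let $A$ be a real matrix with rows $a_1,\dots,a_{n-1}\in\R^m$. For measurable functions $f_j$ on $\R$ put
\[
T_A^*(f_1,\dots,f_{n-1})(x):=\sup_{r>0}\frac1{(2r)^m}\int_{[-r,r]^m}\prod_{j=1}^{n-1}|f_j(x+a_j\cdot\vec t\,)|\,d\vec t .
\]
We are interested in the inequality
\begin{equation}\label{goal}
\|T_A^*(f_1,\dots,f_{n-1})\|_p\le C\prod_{j=1}^{n-1}\|f_j\|_{p_j},\qquad \frac1p=\sum_{j=1}^{n-1}\frac1{p_j}.
\end{equation}
It controls the almost everywhere convergence of these averages as $r\to0$. When $A$ has integer entries it also transfers to the corresponding ergodic averages; see \cite{DTT}. Two special cases show what is at stake.

\subsection{Bilinear averages}
For the rows $1,\alpha$, with $\alpha\ne0,1$, the operator is
\begin{equation}\label{bilinear}
\sup_{r>0}\frac1{2r}\int_{-r}^r|f_1(x+t)f_2(x+\alpha t)|\,dt .
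\end{equation}
H\"older's inequality gives \eqref{goal} for $p>1$. Lacey \cite{La} proved it for $p_1,p_2>1$ and $p>2/3$, and it is asked in \cite{DTT} whether $2/3$ is the true limit. The restricted weak type estimate at $p=1/2$ is false \cite{AG}. For the bilinear Hilbert transform, weak $L^{2/3}$ bounds were recently obtained by Di Plinio \cite{DP} and Hu \cite{Hu}.

\subsection{Averages along squares}
For the rows $(1,0),(0,1),(1,1)$ and exponents $p_j>1$, the Hardy--Littlewood theorem gives \eqref{goal} when $1/p<2$. Demeter, Tao and Thiele \cite{DTT} extended this to $1/p<5/2$. Their main theorem provides such a gain of $1/2$ for a general matrix.

\subsection{Main results}
For $0<\epsilon<1/4$, let $S_{A,\epsilon}$ consist of the points $x\in\{0,\frac12+\epsilon,1-\epsilon\}^{n-1}$ such that
\begin{itemize}
\item at most one coordinate equals $\frac12+\epsilon$;
\item the rows $a_j$ with $x_j=1-\epsilon$ are linearly independent;
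\item the extended rows $(a_j,1)$ with $x_j\ne0$ are linearly independent.
\end{itemize}
Let $H_A$ be the union over $\epsilon$ of the convex hulls of the sets $S_{A,\epsilon}$. We give a new proof of \cite[Theorem 1.1]{DTT}:

\begin{theorem}[Demeter--Tao--Thiele]\label{main}
If $1<p_j\le\infty$ and $(1/p_1,\dots,1/p_{n-1})\in H_A$, then \eqref{goal} holds.
\end{theorem}

The proof in \cite{DTT} follows Lacey's. It expands the operator in wave packets, sorts the tiles into trees, and proves a maximal Bessel inequality with the help of Bourgain's multi-frequency lemma \cite{Bo}. The later treatments known to us, such as \cite{DOP}, keep this architecture. We use none of these tools, and no bound for a singular integral. Outside the appendix, the results we quote are the Hardy--Littlewood maximal theorem, the Hausdorff--Young inequality and the Gaussian Poincar\'e inequality.

\begin{remark}\label{critical}
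Call $x\in S_{A,\epsilon}$ \emph{critical} if the row with $x_j=\frac12+\epsilon$ is a non-zero multiple of a row with $x_j=1-\epsilon$. For \eqref{bilinear} such points have $p=2/3$. They belong to $H_A$ as it is defined in \cite{DTT}, but the argument there requires $p>2/3$, and the bilinear example there describes $H_A$ without them. Sections \ref{s:red}--\ref{s:mono} give the whole range established in \cite{DTT}; see Remark \ref{open}. To cover the statement exactly as it stands, we prove the following in the appendix. We have not found it in the literature.
\end{remark}

\begin{theorem}\label{beyond}
There is an absolute constant $0<c<1/8$ such that, for each $\alpha\ne0,1$, the operator \eqref{bilinear} obeys \eqref{goal} with $(1/p_1,1/p_2)=(\frac34-c,\frac34+2c)$. In particular $p<2/3$.
\end{theorem}

We dominate the averages at scale $\sqrt t$ by a Gaussian $n$-linear form $\Lambda(t)$, and bound the variation of $\Lambda$ by the decrease of an energy. The energy is the integral of a convex function of the smoothed spectrograms of the $n$ functions. A supremum over scales makes the functions depend on the scale, and each change in them has to be paid for in energy. Changing a function of size $a$ costs only $O(a^2)$ per unit length, and this is the source of the gain of $1/2$.

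The closest precedent for the method is OpenAI's proof \cite{OA} of the $L^3\times L^3\to L^{3/2}$ bound for the maximal triangular Hilbert transform. It too has an energy that decreases under a heat flow and jumps when the dual function is switched on or off. Earlier telescoping arguments of this kind are due to Kova\v c \cite{Ko} and Durcik \cite{Du}. The energy in \cite{OA} is a matrix trace. Ours is a scalar integral over the phase plane, and is adapted to unequal exponents and to local $L^r$ norms with $r<2$. The integration by parts in Lemma \ref{dissipation} is modelled on Carlen's identities for the coherent state transform \cite{Ca}. Lemma \ref{split} is a local form of the Rademacher--Menshov and Christ--Kiselev \cite{CK} argument. The first reduction below follows \cite{DTT}, and the second is a stopping time argument familiar from sparse domination, as in \cite{CDO}.

In Section \ref{s:red} we reduce Theorem \ref{main} to an estimate on the unit interval. Section \ref{s:form} introduces $\Lambda$. In Section \ref{s:overview} we state the two properties of the energy and deduce the theorem from them. They are verified in Sections \ref{s:energy} and \ref{s:mono}. The appendix (Section \ref{s:app}) proves Theorem \ref{beyond}.

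\section{Interpolation and localization reductions}\label{s:red}

We write $X\lesssim Y$ for $X\le CY$, where $C$ may depend on the exponents and on the coefficients of the operator. The average of $f$ over an interval $I$ is $\langle f\rangle_I$, and $\M$ is the uncentred Hardy--Littlewood maximal operator. The half-open dyadic intervals of length $2^{-k}$ form the set $\D_k$.

Fix non-zero reals $b_1,\dots,b_n$ with $b_1+\dots+b_n=0$, where $n\ge3$. Let $\Sigma:=\{\vec t\in\R^{n-1}:\sum_{j<n}b_jt_j=0\}$ and
\[
T^*(f_1,\dots,f_{n-1})(x):=\sup_{r>0}r^{2-n}\int_{\Sigma\cap[-r,r]^{n-1}}\prod_{j<n}|f_j(x+t_j)|\,d\vec t .
\]

\begin{theorem}[First reduction]\label{first}
The operator $T^*$ is bounded from $L^{p_1}\times\dots\times L^{p_{n-1}}$ to $L^p$ if $1<p_j<2$ and $1/p=\sum_{j<n}1/p_j<n-\frac32$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorems \ref{first} and \ref{beyond}]
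The set of points $x=(1/p_j)$ at which \eqref{goal} holds is convex. Indeed, let $x=(1-\theta)y+\theta z$ with $0<\theta<1$, and let $f_j\ge0$ have norm one in $L^{1/x_j}$. Put $g_j=f_j^{y_j/x_j}$ and $h_j=f_j^{z_j/x_j}$, or $g_j=h_j=f_j$ if $x_j=0$. These have norm one in $L^{1/y_j}$ and $L^{1/z_j}$. By H\"older's inequality $T_A^*(\vec f)\le T_A^*(\vec g)^{1-\theta}T_A^*(\vec h)^\theta$, and a second application gives \eqref{goal} at $x$.

We may therefore take $x\in S_{A,\epsilon}$. Let $J=\{j:x_j\ne0\}$, and bound the functions with $j\notin J$ by their $L^\infty$ norms. Let $V\subset\R^J$ be the range of $\vec t\mapsto(a_j\cdot\vec t\,)_{j\in J}$. This map sends normalized measure on $[-r,r]^m$ to a measure on $V\cap[-Cr,Cr]^J$ with density $O(r^{-\dim V})$. If $V=\R^J$, the operator is thus dominated by $\prod_{j\in J}\M f_j$, and we are done.

Otherwise the rows indexed by $J$ satisfy a relation $\sum b_ja_j=0$. It is unique up to scaling, and its support $J_0$ contains the index with $x_j=\frac12+\epsilon$. Moreover $\sum b_j\neq0$, since the extended rows are independent. Now
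\[
V=\Big\{\sum_{j\in J_0}b_jt_j=0\Big\}\times\R^{J\setminus J_0},
\]
so the operator is dominated by $\prod_{j\in J\setminus J_0}\M f_j$ times one further factor. By H\"older's inequality it suffices to bound that factor. If $J_0=\{j\}$, it is $|f_j|$. Otherwise it is an operator $T^*$ with $|J_0|$ inputs and last coefficient $-\sum b_j$, and
\[
\sum_{j\in J_0}x_j=(|J_0|+1)-\tfrac32-(|J_0|-2)\epsilon .
\]
So Theorem \ref{first} applies if $|J_0|\ge3$.

The case $|J_0|=2$ is the critical one. Here we must bound \eqref{bilinear} at $y=(1-\epsilon,\frac12+\epsilon)$. Let $z$ be the point in Theorem \ref{beyond}. For small $\theta>0$ the point $y+\theta(y-z)$ is covered by Theorem \ref{first}, and convexity gives the bound at $y$.
\end{proof}

\begin{remark}\label{open}
Theorem \ref{beyond} was used only at critical points $x$. For these, Theorem \ref{first} already gives \eqref{goal} at $\theta x$ when $\theta<1$ is close to $1$. By convexity, Theorem \ref{first} alone therefore gives every $\theta H_A$ with $0\le\theta<1$, and all of $H_A$ when there are no critical points. It is the statement from which the main theorem is derived in \cite[Theorem 2.1]{DTT}.
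\end{remark}

Next we localize. For an interval $I$ and non-negative $f_j$, set
\[
T_I(f_1,\dots,f_{n-1})(x):=1_I(x)\,|I|^{2-n}\int_\Sigma\prod_{j<n}(f_j1_I)(x+t_j)\,d\vec t .
\]
A finite collection $\I$ of dyadic subintervals of $[0,1)$ is \emph{upward closed} if it contains $[0,1)$ and the parent of each of its other members.

\begin{theorem}[Second reduction]\label{second}
Let $1<r_1,\dots,r_n<2$ have dual exponents $q_j=r_j'$ with $\sum_{j=1}^n1/q_j=1$. Let $\I$ be upward closed, and let $f_1,\dots,f_{n-1}\ge0$ be bounded, with
\begin{equation}\label{hyp}
\langle f_j^{r_j}\rangle_I\le1\qquad(I\in\I,\ j<n).
\end{equation}
Then $\|\max_{I\in\I}T_I(\vec f)\|_1\lesssim1$.
\end{theorem}

\begin{lemma}[Localization]\label{local}
Let $1<r_j<p_j<\infty$ for $j<n$, and let $1/p=\sum_{j<n}1/p_j$. Suppose that $\|\max_{I\in\I}T_I(\vec f)\|_p\lesssim1$ for all upward closed $\I$ and all bounded $f_j\ge0$ obeying \eqref{hyp}. Then $T^*$ is bounded from $L^{p_1}\times\dots\times L^{p_{n-1}}$ to $L^p$.
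\end{lemma}

\begin{proof}
Every interval lies in an interval at most six times as long from one of the three grids $\{2^{-k}([0,1)+l+(-1)^k\omega):k,l\in\Z\}$, $\omega\in\{0,\frac13,\frac23\}$. So it suffices to bound $\sup_IT_I(\vec f)$ with $I$ in one grid. By monotone convergence we may take the $f_j\geq0$ bounded and compactly supported, and we normalize $\|f_j\|_{p_j}=1$. Put $\beta=\min_jp_j/r_j>1$ and $\varphi=\sum_jf_j^{p_j/\beta}$, so that $\|\varphi\|_\beta\le n$.

For $\lambda\in2^\Z$, let $\I_\lambda$ consist of the grid intervals $I$ with $\lambda<\sup_{J\supset I}\langle\varphi\rangle_J\le2\lambda$, where $J$ runs over the grid. If $I$ lies in no $\I_\lambda$, then $T_I(\vec f)=0$. Each $I\in\I_\lambda$ lies in a maximal grid interval $I_0$ with $\langle\varphi\rangle_{I_0}>\lambda$, and for $I\subset J\subset I_0$ we have $\langle f_j^{r_j}\rangle_J^{1/r_j}\le(2\lambda)^{\beta/p_j}$. Map $I_0$ affinely onto $[0,1)$. The hypothesis and monotone convergence give
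\[
\int\sup_{I\in\I_\lambda,\,I\subset I_0}T_I(\vec f)^p\lesssim\lambda^\beta|I_0| .
\]
For fixed $\lambda$ the $I_0$ are disjoint subsets of $\{\M\varphi>\lambda\}$. Hence
\[
\int\sup_IT_I(\vec f)^p\lesssim\sum_\lambda\lambda^\beta|\{\M\varphi>\lambda\}|\lesssim\|\M\varphi\|_\beta^\beta\lesssim1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{first} assuming Theorem \ref{second}]
The hypothesis says that $\sum_{j<n}1/p_j'>1/2$. Choose $1<r_j<p_j$ with $1/2<\sum_{j<n}1/r_j'<1$. The equation $\sum_{j\le n}1/r_j'=1$ then defines $r_n\in(1,2)$. Since $p<1$ and $\max_{I\in\I}T_I(\vec f)$ is supported in $[0,1)$, Theorem \ref{second} supplies the hypothesis of Lemma \ref{local}.
\end{proof}

\section{Gaussian representation}\label{s:form}

We now fix $r_j,q_j$ as in Theorem \ref{second}. A \emph{test function} is a bounded measurable function of compact support. Let $G_t(y):=(2\pi t)^{-1/2}e^{-y^2/2t}$. For $\xi\in\R$, $t>0$ and $1\le j\le n$ define
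\begin{equation}\label{Udef}
U_j^{\xi,t}f(x):=\int f(x-y/b_j)\,e^{i\xi y}G_t(y)\,dy,\qquad L_j:=\frac1{ib_j}\partial_x-\xi .
\end{equation}
These operators multiply $e^{ib_j\eta x}$ by $e^{-t(\eta-\xi)^2/2}$ and by $\eta-\xi$ respectively. Thus $U_j^{\xi,t}=e^{-tL_j^2/2}$. For test functions $f_1,\dots,f_n$ let
\[
\Lambda(t)=\Lambda(t;f_1,\dots,f_n):=\sqrt t\iint\prod_{j=1}^nU_j^{\xi,2t}f_j(x)\,dx\,d\xi .
\]

Let $\Gamma:=\{z\in\R^n:b\cdot z=0\}$. Substitute $z_j=x-y/b_j$ in \eqref{Udef} and apply Fourier inversion in $\xi$. With a constant $C_b>0$ this gives
\begin{equation}\label{physical}
\Lambda(t)=C_b\sqrt t\int_\Gamma\prod_jf_j(z_j)\Big(\int\prod_jG_{2t}(b_j(x-z_j))\,dx\Big)dz .
\end{equation}
The inner integral is positive, and is $\gtrsim t^{(1-n)/2}$ when all the $z_j$ lie in an interval of length $\sqrt t$. Also $(x,\vec t\,)\mapsto(x+t_1,\dots,x+t_{n-1},x)$ is a linear isomorphism from $\R\times\Sigma$ to $\Gamma$. So on non-negative functions $\Lambda(t)$ is monotone in each argument, and
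\begin{equation}\label{dominate}
\sum_{I\in\D_k}\int T_I(f_1,\dots,f_{n-1})f_n\lesssim\Lambda(4^{-k};f_1,\dots,f_n).
\end{equation}

We also need a formula for $\Lambda''$. Suppose that $f_j\in C_c^\infty$, and write $f_j(x)=\int F_j(\eta)e^{ib_j\eta x}\,d\eta$. For $\eta\in\R^n$ with mean $\bar\eta$ let $Q(\eta):=\sum_j(\eta_j-\bar\eta)^2$, so that $\sum_j(\eta_j-\xi)^2=Q(\eta)+n(\xi-\bar\eta)^2$. Let $R(\eta)=\sum_\kappa c_\kappa\eta^\kappa$ be a polynomial that is invariant under translation by multiples of $(1,\dots,1)$. Integrating first in $x$ and then in $\xi$, we find
\begin{equation}\label{symbol}
\sqrt t\iint\sum_\kappa c_\kappa\prod_jL_j^{\kappa_j}U_j^{\xi,2t}f_j\,dx\,d\xi
=C_b'\int_\Gamma R(\eta)e^{-tQ(\eta)}\prod_jF_j(\eta_j)\,d\eta .
\end{equation}
For $R=1$ this is $\Lambda(t)$. Since $Q>0$ almost everywhere on $\Gamma$, both $\Lambda(t)$ and $\Lambda'(t)$ tend to zero as $t\to\infty$.

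From now on take, with indices modulo $n$,
\[
R(\eta):=Q(\eta)^2-\Big(1-\frac1n\Big)^2(b\cdot\eta)\sum_{j=1}^n\frac{(\eta_j-\eta_{j+1})^2(\eta_j-\eta_{j+2})}{b_j}.
\]
This homogeneous quartic has the required invariance because $\sum b_j=0$. Since $n\ge3$, it vanishes at each coordinate vector. In other words, \emph{every monomial of $R$ involves at least two variables}. As $R=Q^2$ on $\Gamma$, \eqref{symbol} yields
\begin{equation}\label{Wdef}
\Lambda''(t)=\sqrt t\iint W\,dx\,d\xi,\qquad W:=\sum_\kappa c_\kappa\prod_jL_j^{\kappa_j}U_j^{\xi,2t}f_j .
\end{equation}

\section{High-level structure of the proof}\label{s:overview}

Write $\Lambda_k:=\Lambda(4^{-k})$ for $k\ge0$, and put $\Lambda_{-1}:=0$ and $\Delta_k:=\Lambda_k-\Lambda_{k-1}$.

\begin{definition}[Size]
With $\hat g(\xi)=\int g(x)e^{-2\pi ix\xi}dx$, the \emph{$j$-size} of $f$ on $I$ is
\[
\size_j(f,I):=|I|^{-1/r_j}\sup_{|g|\le|f|1_I}\|\hat g\|_{q_j}.
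\]
\end{definition}

This is a seminorm, monotone in $|f|$ and unchanged when $f$ and $I$ are dilated together. By the Hausdorff--Young inequality,
\begin{equation}\label{HY}
\size_j(f,I)\le\langle|f|^{r_j}\rangle_I^{1/r_j}.
\end{equation}
Only the appendix exploits the difference between the two sides. The $j$-th entry of an $n$-tuple is always measured by its $j$-size.

\begin{proposition}[Energy]\label{energy}
There are finite non-negative functionals $\En_k$, $k\ge-1$, on $n$-tuples of test functions, with $\En_{-1}=0$ and $\En_k(\vec0)=0$, that have the following two properties for $k\ge0$. First,
\begin{equation}\label{mono}
|\Delta_k(\vec f)|\lesssim\En_k(\vec f)-\En_{k-1}(\vec f).
\end{equation}
Second, let $\vec f$ and $\vec g$ differ only in the $j$-th entry. Suppose that on every $I\in\D_k$ all entries have size at most $1$, and $f_j,g_j$ have size at most $a$. Then
\begin{equation}\label{stable}
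|\En_k(\vec f)-\En_k(\vec g)|\lesssim a\sum_{I\in\D_k}|I|\size_j(f_j-g_j,I).
\end{equation}
\end{proposition}

We assume this for the rest of the section, and let the functions depend on the scale.

\begin{definition}[Cost]
A \emph{sequence} is a family $(f^k)_{k\ge0}$ of test functions supported in $[0,1)$, with $f^k=0$ for large $k$. It has \emph{$j$-type $(a,N)$}, where $a>0$ and $N\ge1$, if
\begin{itemize}
\item $f^k$ and $f^{k+1}$ have $j$-size at most $a$ on each $I\in\D_k$, for every $k$;
\item the intervals $I\in\D_k$ on which $f^k$ and $f^{k+1}$ do not coincide have total length at most $N$, summed over all $k$.
\end{itemize}
Its \emph{$j$-cost} $\cost_j(f^\bullet)$ is the infimum of $\sum_la_lN_l^{1/2}$ over all ways of writing it, almost everywhere, as a finite sum of sequences of $j$-types $(a_l,N_l)$.
\end{definition}

\begin{lemma}[Telescoping]\label{telescope}
For any $n$ sequences,
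\[
\sum_{k\ge0}|\Delta_k(f_1^k,\dots,f_n^k)|\lesssim\prod_{j=1}^n\cost_j(f_j^\bullet).
\]
\end{lemma}

\begin{proof}
By multilinearity we may assume that $f_j^\bullet$ has $j$-type $(a_j,N_j)$, and then that $a_j=N_j^{-1/2}\le1$. We must bound the sum by $O(1)$. By \eqref{mono} it is at most a constant times
\[
\sum_{k\ge0}\big(\En_k(\vec f^{\,k})-\En_{k-1}(\vec f^{\,k})\big)=\sum_{k\ge0}\big(\En_k(\vec f^{\,k})-\En_k(\vec f^{\,k+1})\big).
\]
Change one entry at a time and apply \eqref{stable}. The result is $\lesssim\sum_ja_j^2N_j=n$.
\end{proof}

\begin{lemma}[Splitting]\label{split}
Let $[0,1)\supset F_0\supset F_1\supset\cdots$ be measurable sets, empty for large $k$. Suppose that $\langle1_{F_k}\rangle_I\le\delta$ and $\size_j(1_{F_k},I)\le a$ for all $k\ge0$ and $I\in\D_k$, where $a,\delta>0$. Then
\[
\cost_j(1_{F_\bullet})\lesssim\sum_{l\ge1}2^{l/2}\min\big(a,(2^{-l}\delta)^{1/r_j}\big).
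\]
In particular $\cost_j(1_{F_\bullet})\lesssim1$, since $r_j<2$ and one may take $a=\delta=1$.
\end{lemma}

\begin{proof}
For each $l\ge0$ we build sets $F_k^l\subset F_k$ that are updated only when they have fallen too far behind. Put $F_k^l=\emptyset$ for large $k$ and work downwards in $k$. For $I\in\D_k$ let
\[
F_k^l\cap I:=\begin{cases}F_k\cap I&\text{if }|(F_k\setminus F_{k+1}^l)\cap I|>2^{-l}\delta|I|,\\ F_{k+1}^l\cap I&\text{otherwise.}\end{cases}
\]
Then $F_{k+1}^l\subset F_k^l\subset F_k$, and $F_k\setminus F_k^l$ has density at most $2^{-l}\delta$ in each $I\in\D_k$. An update on $I$ adds measure at least $2^{-l}\delta|I|$, while $|F_0|\le\delta$. So the updated intervals have total length at most $2^l$.

For $l=0$ there are no updates, so $F_k^0=\emptyset$. For large $l$, the threshold is below each of the finitely many non-zero densities $\langle1_{F_k\setminus F_{k+1}}\rangle_I$, $I\in\D_k$, and then $F_k^l=F_k$ up to null sets for all $k$. Thus $1_{F_k}$ is almost everywhere a finite sum of the functions $d_l^k:=1_{F_k^l}-1_{F_k^{l-1}}$, $l\ge1$.

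On each $I\in\D_k$, both $|d_l^k|$ and $|d_l^{k+1}|$ are at most $1_{F_k}$ and have average at most $3\cdot2^{-l}\delta$. By \eqref{HY}, the sequence $d_l^\bullet$ has $j$-type $(\min(a,(3\cdot2^{-l}\delta)^{1/r_j}),2^{l+1})$.
\end{proof}

\begin{corollary}[Maximal estimate]\label{maximal}
Let $f_1^\bullet,\dots,f_{n-1}^\bullet$ be non-negative sequences, non-increasing in $k$. Then
\[
\Big\|\max_{k\ge0}\max_{I\in\D_k}T_I(f_1^k,\dots,f_{n-1}^k)\Big\|_1\lesssim\prod_{j<n}\cost_j(f_j^\bullet).
\]
\end{corollary}

\begin{proof}
For $x\in[0,1)$ let $k(x)$ be the least $k$ at which the maximum is attained. Let $h^k$ be the indicator function of $\{x\in[0,1):k(x)\ge k\}$. Write $\vec f^{\,k}=(f_j^k)_{j<n}$. By \eqref{dominate} and the monotonicity of $\Lambda_k$ in its arguments, the norm is at most a constant times
\begin{align*}
\sum_{k\ge0}\Lambda_k(\vec f^{\,k},h^k-h^{k+1})&\le\sum_{k\ge0}\big(\Lambda_k(\vec f^{\,k},h^k)-\Lambda_k(\vec f^{\,k+1},h^{k+1})\big)\\
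&=\sum_{k\ge0}\Delta_k(\vec f^{\,k},h^k).
\end{align*}
Apply Lemma \ref{telescope}, and note that $\cost_n(h^\bullet)\lesssim1$ by Lemma \ref{split}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Let $X_k$ be the union of the intervals in $\I\cap\D_k$. These sets decrease with $k$. The sequence $f_j1_{X_k}$ can change on $I\in\D_k$ only if a child of $I$ lies in $X_k\setminus X_{k+1}$. By \eqref{hyp} and \eqref{HY}, it therefore has $j$-type $(1,2)$. Now use Corollary \ref{maximal}.
\end{proof}

It remains to prove Proposition \ref{energy}.

\section{The energy, and proof of \eqref{stable}}\label{s:energy}

Fix an integer $\nu\ge\max_jq_j$, and for $s\ge0$ set
\[
\phi(s):=\int_0^s\frac{\sigma^\nu\,d\sigma}{(1+\sigma)^{\nu+3/2}},\qquad\Phi(s):=s\phi(s).
\]
Since $\Phi''=2\phi'+s\phi''$ and $-\frac32\phi'\le s\phi''\le\nu\phi'$, we have
\begin{equation}\label{Phi}
\tfrac12\phi'\le\Phi''\le(\nu+2)\phi'.
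\end{equation}
Also $0\le\Phi'(s)\lesssim\min(1,s^\nu)$. Put $\gamma:=2(\nu+2)^2\max_jb_j^{-2}$, and let $P$ denote convolution with $G_{\gamma t}$ in the variable $x$. Given $\vec f$, consider the following functions of $(x,\xi,t)$:
\[
u_j:=U_j^{\xi,t}f_j(x),\qquad s_j:=P|u_j|^2,\qquad\rho:=\max_js_j^{q_j/2}.
\]
The energy is defined by
\begin{gather*}
B(s_1,\dots,s_n):=\int_0^\infty\Phi\Big(\sum_j\lambda^{-2/q_j}s_j\Big)\,d\lambda,\\
e(t):=\sqrt t\iint B(s_1,\dots,s_n)\,dx\,d\xi,\qquad\En_k(\vec f):=\int_1^\infty e(4^{-k}\tau)\,\frac{d\tau}{\tau^2}\quad(k\ge0).
\end{gather*}
For $\lambda\ge\rho$ the argument of $\Phi$ is at most $n(\rho/\lambda)^{2/\nu}$. As $q_j>2$, it follows that $B$ is finite and
\begin{equation}\label{dB}
0\le\frac{\partial B}{\partial s_j}\lesssim\int_0^\infty\lambda^{-2/q_j}\min(1,\rho^2/\lambda^2)\,d\lambda\lesssim\rho^{1-2/q_j}.
\end{equation}

We now prove \eqref{stable}. Since $\En_k(\vec f)=2^{-k}\En_0(\vec f(2^{-k}\cdot))$, we may take $k=0$, so that only times $t\ge1$ occur. Write $S_jf:=(P|U_j^{\xi,t}f|^2)^{1/2}$, which at each point is a seminorm of $f$. Let $\omega_t(x):=t^{-1/2}(1+|x|/\sqrt t)^{-2}$.

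Let $I\in\D_0$ have centre $x_I$. Up to a constant, a phase and a fixed dilation, $\xi\mapsto U_j^{\xi,t}(f1_I)(x)$ is the Fourier transform of $f1_I\,G_t(b_j(x-\cdot))$. This function is $O(\omega_t(x-x_I)|f|1_I)$, so
\[
\|U_j^{\xi,t}(f1_I)(x)\|_{L^{q_j}(d\xi)}\lesssim\omega_t(x-x_I)\size_j(f,I).
\]
The same bound holds for $S_j(f1_I)$, by Minkowski's inequality in $L^{q_j/2}$ and the estimate $P(\omega_t^2)\lesssim\omega_t^2$. Summing over $I$,
\begin{equation}\label{Sbound}
\|S_jf\|_{L^{q_j}(d\xi)}\lesssim\sum_{I\in\D_0}\omega_t(x-x_I)\size_j(f,I).
\end{equation}

Mark with a tilde the quantities formed from $\vec g$. By \eqref{dB},
\[
|B-\tilde B|\lesssim(\rho+\tilde\rho)^{1-2/q_j}\,(S_jf_j+S_jg_j)\,S_j(f_j-g_j).
\]
Since $\sum_I\omega_t(x-x_I)\lesssim1$, \eqref{Sbound} gives $\int(\rho+\tilde\rho)\,d\xi\lesssim1$ and $\|S_jf_j+S_jg_j\|_{L^{q_j}(d\xi)}\lesssim a$. Apply H\"older's inequality in $\xi$, use \eqref{Sbound} for the last factor, and integrate in $x$. We obtain
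\[
\iint|B-\tilde B|\,dx\,d\xi\lesssim a\sum_{I\in\D_0}\size_j(f_j-g_j,I)\qquad(t\ge1).
\]
Integration against $t^{-3/2}dt$ proves \eqref{stable}.

Replacing each $f_j$ by $\lambda^{1/q_j}f_j$ multiplies $B$ by $\lambda$, so the size hypotheses can always be arranged. The last estimate therefore also shows that $\En_k$ is finite (compare with $\vec0$, one entry at a time). Together with \eqref{HY}, it shows that $\En_k$ is continuous under bounded almost everywhere convergence of functions with a common compact support.

\section{Proof of \eqref{mono}}\label{s:mono}

By \eqref{physical}, $\Lambda_k$ has the same continuity property. So we may assume that $f_j\in C_c^\infty$. Then the $u_j$ and their derivatives are Schwartz functions of $(x,\xi)$, locally uniformly in $t$, which justifies the calculus below. At each point $(x,\xi,t)$ put
\[
s:=\sum_js_j,\qquad v:=\min_{\theta\in\R}\sum_jP|(L_j-\theta)u_j|^2 .
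\]
Thus $v$ measures how far the $u_j$ are, near $x$, from multiples of the waves $e^{ib_j(\xi+\theta)x}$ with a common $\theta$. We show that $v$ bounds the loss of energy from below and $|W|$ from above.

\begin{lemma}[Dissipation]\label{dissipation}
We have
\[
-\frac d{dt}\Big(\sqrt t\iint\Phi(s)\,dx\,d\xi\Big)\ge\frac{\sqrt t}2\iint\phi'(s)\,s\,v\,dx\,d\xi .
\]
\end{lemma}

\begin{proof}
Define
\begin{gather*}
m_1:=\sum_jP\re(\bar u_jL_ju_j),\qquad m_2:=\sum_jP|L_ju_j|^2,\\
w:=-\sum_jb_j^{-1}P\im(\bar u_jL_ju_j).
\end{gather*}
Then $v=\min_\theta(m_2-2\theta m_1+\theta^2s)$, so $sv=sm_2-m_1^2$. Replacing $L_j$ by $L_j-\theta$ does not change $w$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{w}
w^2\le sv\max_jb_j^{-2}.
\end{equation}

From $\partial_x=ib_j(L_j+\xi)$ we get $\partial_x(\bar u_jL_ju_j)=ib_j(\bar u_jL_j^2u_j-|L_ju_j|^2)$, and hence
\[
\sum_jP\re(\bar u_jL_j^2u_j)=m_2-\partial_xw .
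\]
We also have $\partial_\xi u_j=tL_ju_j$, $\partial_\xi(L_ju_j)=-u_j+tL_j^2u_j$ and $\partial_tu_j=-\frac12L_j^2u_j$, while $\partial_tG_{\gamma t}=\frac\gamma2G_{\gamma t}''$. Therefore
\begin{gather*}
\partial_\xi s=2tm_1,\qquad\partial_\xi m_1=-s+t(2m_2-\partial_xw),\\
\partial_ts=-m_2+\partial_xw+\tfrac\gamma2\partial_x^2s .
\end{gather*}
Below, $\phi$, $\Phi$ and their derivatives are evaluated at $s$. Expanding the identity $\iint\partial_\xi(\phi\,m_1)=0$ gives
\[
\iint\frac{\Phi}{2t}=\iint\Big(\phi'm_1^2+\phi\,m_2-\frac12\phi\,\partial_xw\Big).
\]
Add $\iint\Phi'\partial_ts$ to both sides, use $\Phi'=\phi+s\phi'$, and integrate by parts in $x$. The result is
\[
-\frac1{\sqrt t}\frac d{dt}\Big(\sqrt t\iint\Phi\Big)=\iint\Big(\phi'sv+\big(\Phi''-\tfrac12\phi'\big)w\,\partial_xs+\frac\gamma2\Phi''(\partial_xs)^2\Big).
\]
By \eqref{Phi}, \eqref{w} and the choice of $\gamma$, the middle term has absolute value at most
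\[
(\nu+2)\phi'\,|w\,\partial_xs|\le\frac12\phi'sv+\frac\gamma4\phi'(\partial_xs)^2\le\frac12\phi'sv+\frac\gamma2\Phi''(\partial_xs)^2 .\qedhere
\]
\end{proof}

\begin{lemma}[Second order vanishing]\label{vanish}
The function $W$ in \eqref{Wdef} satisfies $t|W|\lesssim s^{(n-2)/2}v$ at every point.
\end{lemma}

\begin{proof}
Fix $(x,\xi,t)$, and a $\theta$ that attains the minimum in $v$. Let $\|\cdot\|$ be the $L^2$ norm of the probability measure $G_{\gamma t}(x-y)\,dy$. Consider the multilinear form
\[
\mathcal W(g_1,\dots,g_n):=\sum_\kappa c_\kappa\prod_jL_j^{\kappa_j}U_j^{\xi,t}g_j(x)
\]
on bounded functions. By the semigroup property, $W=\mathcal W(u_1,\dots,u_n)$. The operator $L_j^lU_j^{\xi,t}$ is given by \eqref{Udef} with $(-i)^lG_t^{(l)}$ in place of $G_t$. Since $\gamma b_j^2>1/2$, the Cauchy--Schwarz inequality gives $|L_j^lU_j^{\xi,t}g(x)|\lesssim t^{-l/2}\|g\|$ for $l\le4$. Hence
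\[
|\mathcal W(g_1,\dots,g_n)|\lesssim t^{-2}\prod_j\|g_j\| .
\]

Let $\chi_j(y):=e^{ib_j(\xi+\theta)y}$. By the translation invariance of $R$, we may replace every $L_j$ in $\mathcal W$ by $L_j-\theta$, which annihilates $U_j^{\xi,t}\chi_j$. Each monomial of $R$ involves at least two variables. So $\mathcal W$ vanishes whenever $g_j=\chi_j$ for all but at most one $j$.

Write $u_j=\zeta_j\chi_j+h_j$, where $\zeta_j$ is a constant and $h_j$ is orthogonal to $\chi_j$. Then $|\zeta_j|,\|h_j\|\le\sqrt s$. The Gaussian Poincar\'e inequality says that a function $F$ has variance at most $\gamma t\|F'\|^2$ for our measure. Applied to $F=u_j\bar\chi_j$, it gives
\[
\|h_j\|^2\le\gamma tb_j^2\|(L_j-\theta)u_j\|^2\lesssim tv .
\]
Now expand $\mathcal W(u_1,\dots,u_n)$. Only the terms with at least two of the $h_j$ survive, and each is $O(t^{-2}\cdot tv\cdot s^{(n-2)/2})$.
\end{proof}

Apply both lemmas to the functions $\lambda^{-1/q_j}f_j$, and write $s_\lambda,v_\lambda$ for the resulting $s,v$. Since $\sum1/q_j=1$, this replaces $W$ by $W/\lambda$. If $\rho>0$ and $\rho\le\lambda\le2\rho$, then $\frac12\le s_\lambda\le n$, and Lemma \ref{vanish} gives $t|W|/\lambda\lesssim\phi'(s_\lambda)s_\lambda v_\lambda$. If $\rho=0$ then $W=0$. In either case
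\[
t|W|\lesssim\int_0^\infty\phi'(s_\lambda)\,s_\lambda v_\lambda\,d\lambda .
\]
By \eqref{Wdef}, Tonelli's theorem and Lemma \ref{dissipation},
\[
\int_{t_1}^{t_2}t|\Lambda''(t)|\,dt\lesssim e(t_1)-e(t_2)\qquad(0<t_1<t_2<\infty).
\]
As $\Lambda'$ vanishes at infinity, $|\Lambda'(t)|\le\int_1^\infty t|\Lambda''(\tau t)|\,d\tau$. Consequently
\[
|\Lambda(t_1)-\Lambda(t_2)|\le\int_1^\infty\!\!\int_{\tau t_1}^{\tau t_2}t|\Lambda''(t)|\,dt\,\frac{d\tau}{\tau^2}\lesssim\int_1^\infty\big(e(\tau t_1)-e(\tau t_2)\big)\frac{d\tau}{\tau^2}.
\]
This is \eqref{mono} for $k\ge1$. For $k=0$, discard $e(\tau t_2)\ge0$ and let $t_2\to\infty$. The proofs of Proposition \ref{energy} and of Theorems \ref{second} and \ref{first} are complete.\qed

\section{Appendix: the critical points}\label{s:app}

Here we prove Theorem \ref{beyond}, which is needed only for the points in Remark \ref{critical}. Sum set estimates have been applied to related operators by Christ \cite{Ch}, and in work announced in \cite{DTT}. Take $n=3$ and $b=(\alpha,-1,1-\alpha)$, and normalize the measure on $\Sigma$ so that
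\[
T_I(f,g)(x)=\frac{1_I(x)}{|I|}\int(f1_I)(x+t)\,(g1_I)(x+\alpha t)\,dt .
\]
All functions and norms below live on $[0,1)$.

\begin{proposition}\label{gain}
There is an absolute constant $0<c_0\le1/8$ with the following property. Let $4/3<r_1<2$ and $0<\delta\le1$, and let $\I$ be upward closed. Let $f\ge0$ be bounded, and let $E$ be a finite union of dyadic intervals. If $\langle f^{r_1}\rangle_I\le1$ and $\langle1_E\rangle_I\le\delta$ for all $I\in\I$, then
\[
\big\|\max_{I\in\I}T_I(f,1_E)\big\|_{2/3}\lesssim\delta^{3/4+c_0}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{beyond} assuming Proposition \ref{gain}]
Let $c=c_0/4$, $1/r_1=\frac34-\frac c2$ and $1/r=\frac34+3c$. Then $r_1<p_1$, $r<p_2$ and $p<2/3$. By Lemma \ref{local}, it suffices to show that $\|\max_{I\in\I}T_I(f,g)\|_{2/3}\lesssim1$ for bounded $f,g\ge0$ with $\langle f^{r_1}\rangle_I,\langle g^r\rangle_I\le1$ on $\I$. Replacing $g$ by its averages over $\D_K$ and letting $K\to\infty$, we may assume that $g$ is a dyadic step function.

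Now $g\le1+\sum_{l\ge0}2^{l+1}1_{\{g>2^l\}}$, and $\{g>2^l\}$ has density at most $2^{-lr}$ in each $I\in\I$. Apply the proposition to each term and add the $2/3$-th powers. The series converges because $r(\frac34+c_0)>1$.
\end{proof}

We use the Balog--Szemer\'edi--Gowers theorem, combined with the Pl\"unnecke--Ruzsa inequality, in the following form \cite[Chapters 2 and 6]{TV}. There is an absolute constant $C$ such that if $0<\eps\le\frac12$, and a finite set $Y\subset\Z$ contains at least $\eps(\#Y)^3$ solutions of $y_1+y_2=y_3+y_4$, then some $D\subset Y$ has $\#D\ge\eps^C\#Y$ and $\#(D+D-D)\le\eps^{-C}\#D$.

Thicken each integer to a unit interval. Then $\|1_Y*1_Y\|_2^2$ is at most the number of solutions, and $|D+D-D|$ is at most three times the corresponding cardinality. After a dilation we obtain the following, with $C_0=C+2$. If $Y$ is a finite union of intervals in $\D_K$ and $\|1_Y*1_Y\|_{L^2(\R)}^2\ge\eps|Y|^3$, then some $D\subset Y$ of the same kind satisfies
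\begin{equation}\label{BSG}
|D|\ge\eps^{C_0}|Y|,\qquad|D+D-D|\le\eps^{-C_0}|D| .
\end{equation}

\begin{proof}[Proof of Proposition \ref{gain}]
Let $0<\eps\le\frac12$ and $\Theta:=\eps^{-C_0-1}$. Let $X_k$ be the union of $\I\cap\D_k$. Choose $K$ so that $E$ and all members of $\I$ are unions of intervals in $\D_K$.

\emph{Step 1: selection.} Put $E_{-1}:=E$. For $k=0,1,\dots$ in turn, start from the set $E_{k-1}\cap X_k$. As long as there is an $I\in\D_k$ in which the part $Y$ of the current set satisfies
\begin{equation}\label{large}
\|1_Y*1_Y\|_{L^2(\R)}^2>\eps(\delta|I|)^3,
\end{equation}
remove a set $D\subset Y$ as in \eqref{BSG} and put $I_D:=I$. This is possible because $I\in\I$, so that $|Y|\le\delta|I|$. Call what remains $E_k$.

The left side of \eqref{large} is at most $|Y|^3$, so $|Y|\ge\eps\delta|I_D|$ and $|D|\ge\delta|I_D|/\Theta$. The sets $D$ are disjoint and $|E|\le\delta$. Hence
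\begin{equation}\label{count}
\sum_D|I_D|\le\Theta .
\end{equation}
Let $k_D$ be the least $k$ with $|D\cap X_k|\le\eps|D|$, and put $E':=\bigcup_D(D\cap X_{k_D})$. Then $|E'|\le\eps\delta$.

If $I\in\I\cap\D_k$, each point of $E\cap I$ lies in $E_k$ or in some $D$ with $I_D\supset I$. In the second case it lies in $E'$ unless $k<k_D$. Therefore
\begin{equation}\label{three}
\max_{I\in\I}T_I(f,1_E)\lesssim\max_{k\ge0}\max_{I\in\D_k}T_I(f1_{X_k},1_{E_k})+T^*(f,1_{E'})+\sum_DV_D,
\end{equation}
where $V_D$ is the maximum of $T_I(f,1_D)$ over dyadic $I\subset I_D$ with $|I|>2^{-k_D}$.

\emph{Step 2: the first two terms.} Take $r_2=4/3$. Then $q_2=4$, and $\sum1/q_j=1$ defines $r_3\in(1,2)$. If $|g|\le1_Y$, then $\int|\hat g|^4=\int|g*g|^2\le\int(1_Y*1_Y)^2$. Since \eqref{large} fails for $E_k$, we have $\size_2(1_{E_k},I)\le\eps^{1/4}\delta^{3/4}$ for $I\in\D_k$. As before, $f1_{X_k}$ has $1$-type $(1,2)$. By Corollary \ref{maximal} and Lemma \ref{split}, the first term on the right of \eqref{three} has $L^1$ norm
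\[
\lesssim\delta^{3/4}\sum_{l\ge1}2^{l/2}\min(\eps^{1/4},2^{-3l/4})\lesssim\eps^{1/12}\delta^{3/4}.
\]
By Theorem \ref{first} with exponents $(r_1,4/3)$, the second term is $O((\eps\delta)^{3/4})$ in $L^{2/3}[0,1)$.

\emph{Step 3: difference sets.} Fix $D$. For $\ell=2^{-k}$ with $0\le k<k_D$, put $Z_\ell:=(D-D)\cap[-\ell,\ell]$. We have $|D\cap X_k|>\eps|D|$, and $|D\cap I|\le\delta\ell$ for $I\in\I\cap\D_k$. So $D$ meets at least $\eps|D|/(\delta\ell)$ intervals of $\D_k$, and it contains at least a third as many points at mutual distances greater than $2\ell$. The translates of $Z_\ell$ by these points are disjoint subsets of $D+D-D$. By \eqref{BSG},
\begin{equation}\label{thin}
|Z_\ell|\le3\Theta\delta\ell .
\end{equation}

\emph{Step 4: a Vitali covering argument.} Let $\lambda>0$. For each $x$ with $V_D(x)>\lambda$, choose an interval $I_x$ that attains the maximum, and let
\[
Y_x:=\{x+t\in I_x:\ x+\alpha t\in D\cap I_x\}.
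\]
Then $\int_{Y_x}f>\lambda|I_x|$. Select points $x$ one after another, each time taking $|I_x|$ as large as possible subject to $Y_x$ being disjoint from the sets already selected. The selected points satisfy
\[
\sum|I_x|\le\lambda^{-1}\int_{I_D}f\le\lambda^{-1}|I_D| .
\]
As $|I_x|>2^{-k_D}$, the process stops.

If $V_D(x')>\lambda$, then $Y_{x'}$ meets $Y_x$ for some selected $x$ with $|I_x|\ge|I_{x'}|$, and so $I_{x'}\subset I_x$. Write a common point as $x+t=x'+t'$. Then
\[
(1-\alpha)(x'-x)=(x'+\alpha t')-(x+\alpha t)\in Z_{|I_x|}.
\]
By \eqref{thin}, $|\{V_D>\lambda\}|\lesssim\Theta\delta|I_D|/\lambda$. Since $V_D$ is supported in $I_D$, this gives $\int V_D^{2/3}\lesssim(\Theta\delta)^{2/3}|I_D|$. By \eqref{count}, $\|\sum_DV_D\|_{2/3}\lesssim\Theta^{5/2}\delta$.

Altogether, the left side of \eqref{three} is $O(\eps^{1/12}\delta^{3/4}+\Theta^{5/2}\delta)$ in $L^{2/3}$. Choose $\eps=\frac12\delta^{1/(20(C_0+1))}$, so that $\Theta^{5/2}\lesssim\delta^{-1/8}$. The proposition follows with $c_0=1/(240(C_0+1))$.
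\end{proof}

This proves Theorem \ref{beyond}, and with it the remaining cases of Theorem \ref{main}.

\end{document}
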